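# Sharp Geometric Rigidity of Isometries on Sub-Riemannian Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove sharp stability estimates for isometries of curved sub-Riemannian manifolds. On every compact sub-Riemannian manifold of step $s$, a locally $(1+\varepsilon)$-bi-Lipschitz self-mapping differs from an isometry by $O(\varepsilon)$ in the horizontal Sobolev norm and by $O(\varepsilon^{1/s}+\varepsilon)$ in the uniform norm. Nothing is assumed about the growth vector or abnormal geodesics. On oriented equiregular manifolds we prove the Friesecke–James–Müller estimate for arbitrary Sobolev mappings and all $1<p<\infty$. Both results also hold on John domains in every simply connected sub-Riemannian Lie group and in the roto-translation group.

## 1. Introduction

Suppose that every small piece of an elastic body is moved almost rigidly. Is the whole body then moved almost rigidly, and with what error?

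In $\mathbb R^n$ the answer is classical. F. John [Jo] showed that a locally $(1+\varepsilon)$-bi-Lipschitz mapping lies within $C\varepsilon$ of a motion, and Yu. G. Reshetnyak [Re] proved this on John domains in both the uniform and the Sobolev norm. Friesecke, James, and Müller [FJM] removed all pointwise restrictions by proving
$$\min_{R\in SO(n)}\|Df-R\|_{2}\le C\|\operatorname{dist}(Df,SO(n))\|_{2}$$
for every Sobolev mapping of a Lipschitz domain. Conti, Dolzmann, and Müller [CDM] extended this estimate, for $1<p<\infty$, to self-mappings of a compact Riemannian manifold.

In sub-Riemannian geometry, the first result is due to Arcozzi and Morbidelli [AM], who treated the Heisenberg group $\mathbb H^1$ with small powers of $\varepsilon$. Isangulova and Vodopyanov [IV] found the sharp orders, $\varepsilon$ in the Sobolev norm and $\sqrt\varepsilon+\varepsilon$ in the uniform norm, on $\mathbb H^n$ with $n>1$. Isangulova [Is1] then did so on $\mathbb H^1$. The authors of [IV] pose the problem on more general spaces, and their main motivation is the roto-translation group of the model of vision [CS]. To our knowledge, no such estimate has been published beyond Riemannian manifolds and Heisenberg groups.

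The group-theoretic method does not carry over to a curved manifold. Its tangent cones vary from point to point and may have more symmetries than the manifold itself. At singular points they need not be groups, and there is no canonical smooth volume. We solve the problem in this generality.

Let $M$ be a connected smooth manifold with a bracket-generating subbundle $H\subset TM$ carrying a smooth scalar product. Let $d$ be the Carnot–Carathéodory distance. We always assume that $M/\mathrm{Iso}(M)$ is compact, as it is for compact manifolds and for Lie groups. The *step* $s$ is the least number such that commutators of length at most $s$ span $TM$ everywhere. Let $U\subset M$ be a John domain, and assume one of the following:

* **(A1)** $M$ is compact and $U=M$;
* **(A2)** every germ of a local isometry of $M$ is the germ of an isometry of $M$.

We show in the Appendix that (A2) holds if $M$ is simply connected and real-analytic, and also for the roto-translation group.

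To compare mappings, fix a smooth mapping $\iota\colon M\to\mathbb R^L$ that is constant outside a compact set, is an immersion on $\overline U$, and satisfies $\iota(y)\ne\iota(x)$ for $x\in\overline U$, $y\neq x$. For compact $M$ this is just an embedding. Put
$$\mathcal D_p(f)=\inf_{\theta\in\mathrm{Iso}(M)}\|\iota\circ\theta\circ f-\iota\|_{W^{1,p}(U)},$$
where $W^{1,p}$ is the horizontal Sobolev space. The *strain* $e_f(x)$ is the distance, in the operator norm, from the horizontal differential $D_hf(x)$ to the set of linear isometries $H_x\to H_{f(x)}$.

**Theorem 1.** *Let $1<p<\infty$. There are $\varepsilon_0>0$ and $C$ such that every locally $(1+\varepsilon_0)$-bi-Lipschitz mapping $f\colon U\to M$ satisfies*
$$\mathcal D_p(f)\le C\|e_f\|_{L^p(U)}.\tag{1}$$
*Moreover, for every $\varepsilon>0$ and every locally $(1+\varepsilon)$-bi-Lipschitz $f\colon U\to M$ there is an isometry $\theta$ with*
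$$\|\iota\circ\theta^{-1}\circ f-\iota\|_{W^{1,p}(U)}\le C\varepsilon,\qquad \sup_{x\in U}d(f(x),\theta(x))\le C(\varepsilon^{1/s}+\varepsilon).\tag{2}$$

If $M$ is equiregular and oriented, Sobolev mappings have a Jacobian $J_f$. Put $E_f=e_f+\mathbf 1_{\{J_f\le0\}}$. No pointwise hypothesis is then needed.

**Theorem 2.** *Let $M$ be equiregular and oriented, and let $1<p<\infty$. There is $C$ such that every $f\in W^{1,p}(U,M)$ satisfies*
$$\mathcal D_p(f)\le C\|E_f\|_{L^p(U)}.$$
*The same holds with $-J_f$ in place of $J_f$.*

**Corollary.** *Let $M$ be a simply connected Lie group with a left-invariant sub-Riemannian structure, or the roto-translation group. For every John domain $U$ and $1<p<\infty$, in a left-invariant orthonormal frame,*
$$\inf_{\theta\in \mathrm{Iso}(M)}\|D_hf-D_h\theta\|_{L^p(U)}\le C\|E_f\|_{L^p(U)}\quad\text{for all } f\in W^{1,p}(U,M).$$

On compact manifolds the uniform estimate survives even without continuity. It then becomes a theorem of Hyers–Ulam type (see [Va] for normed spaces).

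**Theorem 3.** *Let $M$ be compact, and let $d_R$ be a Riemannian distance on $M$. If a mapping $f\colon M\to M$ satisfies $|d(f(x),f(y))-d(x,y)|\le\varepsilon$ for all $x,y$, then some isometry $\theta$ of $d$ satisfies $\sup d_R(f,\theta)\le C\varepsilon$, and hence $\sup d(f,\theta)\le C\varepsilon^{1/s}$.*

The orders in (2) are sharp for every $s$, and the hypothesis "(A1) or (A2)" cannot be dropped; see Section 6.3. The constants depend on $M$, $U$, $p$, and $\iota$ (in Theorem 3, on $M$ and $d_R$). They are obtained by compactness, so we do not recover the explicit dependence on the domain or the exponential integrability proved in [IV] for $\mathbb H^n$. We do not know whether Theorem 2 has an analogue without equiregularity.

The general scheme, a coercive estimate for the linearized strain combined with small mean oscillation of the differential, is Reshetnyak's [Re, IV]. The final reduction to Killing fields is similar to that in [CDM]. Three ingredients make the scheme work here.

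* We prove Korn's inequality for arbitrary Hörmander vector fields on John domains. It was known on Heisenberg groups [IV, Is2] and, for compactly supported fields, on Carnot groups [VY].
* At singular points we use distance functions as coordinates, as in a well-known proof of the Riemannian Myers–Steenrod theorem. This rests on work of Agrachev [Ag] and Rifford and Trélat [RT].
* Lipschitz truncation, as used in [FJM], is not available for sub-Riemannian targets. We replace it with the center-of-mass smoothing of Kleiner, Müller, and Xie [KMX], applied at a variable scale.

Section 2 collects the basic tools. Section 3 is devoted to the linearized strain. Section 4 proves local rigidity, and Section 5 proves the theorems. The Appendix contains auxiliary results and examples.

## 2. Quasi-isometries

### 2.1. Notation

Put $n=\dim M$ and $m=\operatorname{rank}H$. Fix a smooth positive measure $\mu$, and write $|A|=\mu(A)$. Denote by $g_A$ the mean of $g$ over $A$, and by $\operatorname{osc}(g,A)$ the mean of $|g-g_A|$. The maximal operator over small balls is $\mathcal M$; functions on $U$ are extended by zero. Closed balls are compact. On compact sets, small balls are doubling and satisfy the Poincaré inequality [NSW, HK].

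Fix horizontal fields $X_1,\dots,X_q$ spanning $H$ near $\overline U$. We write $X_I=X_{i_1}\cdots X_{i_l}$ and $|I|=l$. The space $W^{1,p}(U)$ consists of the $g\in L^p(U)$ with all $X_ig\in L^p(U)$.

A mapping belongs to $W^{1,p}(U,M)$ if the functions $d(f(\cdot),z)$, $z\in M$, lie in $W^{1,p}(U)$ and their horizontal gradients have a common majorant in $L^p$. For such mappings of equiregular manifolds [Vo], and for locally Lipschitz mappings in general, differentiation along integral curves of horizontal fields defines $D_hf(x)\colon H_x\to H_{f(x)}$ almost everywhere. The chain rule holds, and $|\nabla_h d(f,z)|\le|D_hf|$. A locally $(1+\varepsilon)$-bi-Lipschitz mapping has $e_f\le\varepsilon$.

The manifold is *equiregular* if commutators of length at most $j$ span a subbundle for every $j$. Its tangent cones $\mathbb G_x$ are then Carnot groups, and we take for $\mu$ Popp's volume [Mo, §10.6]. Almost everywhere, $D_hf(x)$ extends to a graded homomorphism $Df(x)\colon\mathbb G_x\to\mathbb G_{f(x)}$ [Vo]. Its determinant with respect to the oriented Popp volumes is $J_f(x)$. Popp's volume comes from the quotient norms of $H_x^{\otimes j}$ on the layers of $\mathbb G_x$. Therefore
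$$J_f=1+O(E_f)\quad\text{where }E_f\le1.\tag{3}$$

We prove Theorems 1 and 2 together, calling them cases (a) and (b). Put $E=e_f$ in case (a) and $E=E_f$ in case (b).

**Definition 1.** A mapping $f$ is *$\delta$-small* on a ball $B$ if it is locally $(1+\delta)$-bi-Lipschitz on $B$ in case (a), or if $E_B\le\delta$ in case (b).

All arguments in case (b) work for either sign of the Jacobian. Thus we may compose $f$ with any isometry without changing $E$.

### 2.2. Scaling

We use the theorem of Nagel, Stein, and Wainger [NSW] in the form of [SS, §7.1]. Let $D$ be the Euclidean unit ball, and fix a large $\kappa$. For $x$ in a compact set and $r\le r_0$ there is a chart $\Phi=\Phi_{x,r}\colon D\to M$ with the following properties, uniformly in $x$ and $r$:

* $\Phi(0)=x$, $B(x,\kappa r)\subset\Phi(\frac12D)$, and $\Phi(D)\subset B(x,Cr)$;
* for a local orthonormal frame of $H$, multiplied by $r$, the pullbacks $Y_1,\dots,Y_m$ are bounded in every $C^l$, and their commutators of length at most $s$ span uniformly;
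* the density of $\Phi^*\mu/|B(x,r)|$ and its reciprocal are bounded in every $C^l$.

In particular,
$$c|\xi-\xi'|\le r^{-1}d(\Phi(\xi),\Phi(\xi'))\le C|\xi-\xi'|^{1/s}\quad\text{on }\tfrac12D.\tag{4}$$

A *system* is an $m$-tuple of pointwise independent Hörmander fields, regarded as an orthonormal frame. If $r_k\to0$, a subsequence of the rescaled frames $Y^k$ converges in $C^\infty$ to some $Y$. The distances converge too: use the same control for both frames and apply (4).

The limit is a *nilpotent system*. By this we mean that its commutators of length $s+1$ vanish and there are smooth functions $\zeta_j$ with $Y_i\zeta_j=\delta_{ij}$. Indeed, a commutator of length $s+1$ on $M$ is a smooth combination of shorter ones, so it is $O(r_k)$ after rescaling. The $\zeta_j$ are limits of $r_k^{-1}\zeta_j^k\circ\Phi_k$, where $\zeta^k_j(x_k)=0$ and the $d\zeta_j^k(x_k)$ are dual to the frame.

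**Lemma 1.** *Let $B$ be a small ball of radius $r$, and let $\phi\in C_0^\infty(B)$ have zero mean. Then $\phi=\sum X_i^*\psi_i$ with $\psi_i\in C_0^\infty(CB)$. For every $l$ there is $l'$ such that*
$$\max_{|J|\le l}r^{|J|}\|X_J\psi_i\|_\infty\le C_l\,r\max_{|J|\le l'}r^{|J|}\|X_J\phi\|_\infty .$$

*Proof.* In the scaling chart, the Poincaré lemma represents $\phi$ as the divergence of a compactly supported field with controlled derivatives. Expand this field in commutators. Then, for every test function $\omega$, the integral $\int\phi\omega$ is a sum of terms $\int c_IY_I\omega$ with $1\le|I|\le s$. Integrate by parts all derivatives but one, and scale back. ∎

### 2.3. John domains

**Definition 2.** A bounded domain $U$ is a *John domain* if there are $x_*\in U$ and $\beta\ge\alpha>0$ such that each $x\in U$ is joined to $x_*$ by a unit-speed curve $\gamma\colon[0,l]\to U$ with $l\le\beta$ and $\operatorname{dist}(\gamma(t),M\setminus U)\ge\alpha t/l$.

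The following facts are standard [HK, §§8–9; BKL]. The embedding $W^{1,p}(U)\subset L^p(U)$ is compact, and $W^{1,p}(U)\subset L^\infty(U)$ for large $p$. For each $\tau\ge5$ there is a Whitney covering of $U$ by small balls $B$ such that the balls $\tau B$ lie in $U$ and have bounded overlap. Every $B$ is the end of a chain of distinct balls $B_0,\dots,B_l=B$ of this covering, with $B_0$ fixed. Consecutive balls meet and have radii within a factor of 2. Moreover, $B\subset\Lambda B_i$ and $r(B)\le\Lambda r(B_i)$ for a constant $\Lambda$.

For numbers $a(B)\ge0$ and $1<p<\infty$ we have
$$\sum_B|B|\Big(\sum_{B_i\text{ in the chain of }B}a(B_i)\Big)^p\le C\sum_B|B|\,a(B)^p.\tag{5}$$
Indeed, on $B$ the inner sum is at most $\sum_{B'}a(B')\mathbf 1_{\Lambda B'}$. By duality and the maximal theorem, the $L^p$-norm of this function is at most $C\|\sum a(B')\mathbf 1_{B'}\|_p$.

**Lemma 2.** *Fix $\sigma\ge1$. Let $g^\#(x)$ be the supremum of $\operatorname{osc}(g,B)$ over balls $B\ni x$ of radius at most $r_0$ with $\sigma B\subset U$. For bounded $g$ and $1<p<\infty$,*
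$$\|g\|_{L^p(U)}\le C\big(\|g^\#\|_{L^p(U)}+\|g\|_{L^1(U)}\big).$$

*Proof.* Take $\tau$ large. The dyadic Fefferman–Stein inequality on Christ's cubes [Ch] gives $\|g-g_B\|_{L^p(B)}\le C\|g^\#\|_{L^p(\tau B)}$ for every Whitney ball. Also $|g_B-g_{B_0}|\le C\sum_i\inf_{B_i}g^\#$. Apply (5). ∎

### 2.4. Distance coordinates

Let $\mathcal H$ be the sub-Riemannian Hamiltonian, $\mathcal G_t$ its flow, and $\exp_x$ the exponential mapping on $T_x^*M$. A pair $(x,y)$ is *regular* if its points are joined by a unique shortest curve, and this curve is $\exp_x(t\lambda)$, $0\le t\le1$, with $\lambda$ a regular point of $\exp_x$. This notion is symmetric.

Agrachev [Ag, Theorem 1 and Lemma 2] proved the following for complete manifolds. *For every $x$, the set of regular partners of $x$ is open and dense. Regularity persists under small perturbations of the two points and $C^\infty$-small perturbations of the structure. The shortest curve, and hence the distance, depends smoothly on these data.* For nearby points this applies to every system.

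At a regular pair, the differential of $d^2/2$ is $(-\lambda,\mathcal G_1\lambda)$. When $y$ varies, $\lambda$ fills an open set. Consequently:

$(*)$ *Every nonempty open set contains regular partners $q_1,\dots,q_n$ of $x$ such that the functions $d(q_i,\cdot)$ are coordinates near $x$.*

**Lemma 3.** *Let $Y^k\to Y$ and $Y'^k\to Y'$ be $C^\infty$-convergent sequences of systems in dimension $n$. Suppose that mappings $f_k$ between them change distances by at most $\varepsilon_k\to0$ and converge uniformly to $f$ on an open set. Then $f$ is a local diffeomorphism that maps horizontal spaces isometrically. If all $\varepsilon_k=0$, then $f_k\to f$ in $C^\infty_{\rm loc}$.*

*Proof.* The limit preserves distances, so it is open by invariance of domain. Fix $x$. The points $q$ near $x$ for which both $(x,q)$ and $(f(x),f(q))$ are regular form a nonempty open set. By $(*)$, choose $q_i$ in this set so that the functions $d'(f(q_i),\cdot)$ are coordinates near $f(x)$.

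The mappings $\Psi_k=(d_k(q_i,\cdot))_i$ and $\Psi_k'=(d'_k(f_k(q_i),\cdot))_i$ converge in $C^\infty$ near $x$ and $f(x)$, and $|\Psi_k'\circ f_k-\Psi_k|\le C\varepsilon_k$. Thus $f=\Psi'^{-1}\circ\Psi$ is smooth, and the last assertion follows. The same argument applies to $f^{-1}$. Finally, a diffeomorphism preserving lengths maps horizontal spaces isometrically. ∎

In particular, local isometries are smooth; for equiregular manifolds this is the theorem of [CL]. We record two further facts.

*Two local isometries $f,g$ of a connected open set that agree on an open subset coincide.* Indeed, let $x$ be a limit point of the interior of the coincidence set. Choose $q_i$ in that interior, close to $x$, so that the $d(f(q_i),\cdot)$ are coordinates near $f(x)$. These coordinates of $f(y)$ and $g(y)$ agree for $y$ near $x$.

*A smooth mapping between $n$-manifolds that maps horizontal spaces isometrically onto horizontal spaces is a local isometry.* Indeed, it relates two orthonormal frames, hence also their commutators, so its differential is onto.

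## 3. The Operator $S$

For $w\colon U\to\mathbb R^q$ put $Sw=(X_iw_j+X_jw_i)_{i,j}$.

### 3.1. The main lemma for the operator $S$

Extend the scalar product of $H$ to $TM$. For $x$ near $\overline U$, choose a left inverse $\Pi_x$ of $d\iota_x$ depending smoothly on $x$. With a mapping $f$ we associate
$$u=\iota\circ f-\iota,\qquad v=(X_iu)_i,\qquad \tilde v=\min(|v|,1),\qquad w_j=\langle\Pi u,X_j\rangle .$$
Note that $|u|\le C$ and $|v|\le C(1+e_f)$.

**Lemma 4.** *Almost everywhere on $U$,*
$$|v|\le C(|\nabla_hw|+|u|+e_f),\qquad |Sw|\le C(e_f+|u|+\tilde v^2).$$

*Proof.* Let $y=f(x)$. Let $T\colon H_y\to H_x$ be $\Pi_x\,d\iota_y$ followed by the orthogonal projection onto $H_x$. For $y=x$ it is the identity. Hence $T$ lies within $C|u|$ of a linear isometry, and $|d\iota_xT-d\iota_y|\le C|u|$ on $H_y$. Both bounds are trivial when $y$ is far from $x$, since then $|u|\ge c$.

Put $A=T\,D_hf(x)$. Then $A$ lies within $C(e_f+|u|)$ of an orthogonal transformation $R$, and
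$$X_iw_j=\langle(A-I)X_i,X_j\rangle+O(|u|),\qquad |A-I|\le C|v|,\qquad |v|\le C(|A-I|+|u|+e_f).$$
This gives the first inequality. The second follows from $R+R^t-2I=-(R-I)^t(R-I)$ and $|R-I|\le2$. ∎

### 3.2. A differential identity

**Lemma 5.** *There is $N$ with the following property. If $z=X_iw_j$ and $|I|\le2N$, then*
$$X_Iz=\sum_{|J|\le2N}X_Jg_J,$$
*where each $g_J$ is a linear combination of the components of $Sw$ and $w$ with coefficients smooth near $\overline U$.*

*Proof.* Let $\mathfrak f$ be the free nilpotent Lie algebra of step $s$ on the symbols $X_1,\dots,X_q$. Let $\mathcal E$ be the graded left module over its enveloping algebra with generators $w_j$ and relations $X_iw_j+X_jw_i=0$. In $\mathcal E$ we have $X_iw_i=0$, and therefore
$$X_i^{s+1}w_j=-X_i^sX_jw_i=-\big((\operatorname{ad}X_i)^sX_j\big)w_i=0 .$$
Since $\operatorname{ad}X_i$ is locally nilpotent on the enveloping algebra, $X_i$ acts locally nilpotently on $\mathcal E$.

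We now use an argument familiar from [Ka, Ch. 3]. If $X,Z\in\mathfrak f$ act locally nilpotently, then so does $e^{t\operatorname{ad}X}Z$, which acts as $e^{tX}Ze^{-tX}$. Hence the span of such elements contains $[X,Z]$ and is all of $\mathfrak f$. Choose a basis of $\mathfrak f$ consisting of such elements. By the Poincaré–Birkhoff–Witt theorem, $\mathcal E$ is finite-dimensional. Thus it vanishes in degree $2N+1$ for some $N$.

Lift this fact to the free associative algebra. For $|I|=2N$, it expresses $X_IX_iw_j$ through two kinds of terms. The first are $X_J(Sw)$ with $|J|=2N$. The second are $X_{J'}KX_{J''}w$ of total length $2N+1$, where $K$ is a commutator of length $s+1$. For the actual vector fields, $K$ is a smooth combination of shorter commutators, so terms of the second kind have order at most $2N$ in $w$. It remains to move the coefficients inside the derivatives. The case $|I|<2N$ is trivial. ∎

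### 3.3. The coercive estimate

**Proposition 1.** *For $1<p<\infty$ and $w\in W^{1,p}(U,\mathbb R^q)$,*
$$\|\nabla_hw\|_{L^p(U)}\le C\big(\|Sw\|_{L^p(U)}+\|w\|_{L^p(U)}\big).$$

*Proof.* (i) Embed a neighborhood of $\overline U$ in a closed manifold. Extend the $X_i$, and add fields vanishing near $\overline U$, so that Hörmander's condition holds everywhere. Put $\mathcal L=\sum X_i^*X_i$ and $P_t=e^{-t\mathcal L}$.

By the Rothschild–Stein estimates [RS] and duality, $(1+\mathcal L)^{-N}X_J$ is bounded on $L^p$ for $|J|\le2N$. By [JS], for $t\le1$ the symmetric kernel of $P_t$ satisfies
$$|X_Jp_t(x,\cdot)|\le C_J\,t^{-|J|/2}|B(x,\sqrt t)|^{-1}e^{-d(x,\cdot)^2/(Ct)},\tag{6}$$
where $d$ is the control distance of the extended fields. In particular, $\|P_tX_J\|_{p\to p}\le Ct^{-|J|/2}$.

Taylor's formula reads
$$I=\sum_{j<N}\frac{(t\mathcal L)^j}{j!}P_t+R_t\mathcal L^N,\qquad R_t=\int_0^t\frac{t'^{\,N-1}}{(N-1)!}P_{t'}\,dt' .\tag{7}$$
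We claim that
$$\|R_tX_J\|_{p\to p}\le Ct^{N-|J|/2}\quad\text{for }|J|\le2N.\tag{8}$$
For $|J|<2N$, integrate the bound for $P_tX_J$. For $|J|=2N$, write $R_tX_J=R_t(1+\mathcal L)^N\cdot(1+\mathcal L)^{-N}X_J$. The first factor is uniformly bounded by (7) and the previous case.

(ii) Choose $\tau_0<\dots<\tau_{2N}=\tau$ and $l_0>\dots>l_{2N}=2N$, spaced widely enough for the uses of Lemma 1 below. For a Whitney ball $B$ of radius $r$, let $\mathcal T_j(B)$ consist of the $\phi\in C_0^\infty(\tau_jB)$ with $|X_J\phi|\le r^{-|J|}/|B|$ for $|J|\le l_j$. Put $g=|Sw|+|w|$ and
$$a_j(B)=\sup r^j|\langle X_Iz,\phi\rangle|,$$
where the supremum is over $|I|=j$, $\phi\in\mathcal T_j(B)$, and all components $z$ of $\nabla_hw$.

The scaling chart provides a cutoff $\chi\in C_0^\infty(\tau_0B)$ with $\chi=1$ on $B$ and $|X_J\chi|\le C_Jr^{-|J|}$. By Lemma 5,
$$\mathcal L^N(\chi z)=\sum_{|J|\le2N}X_Jh_J,$$
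where the $h_J$ are supported in $\tau_0B$. Here $|h_J|\le Cg$ for $|J|=2N$, and $|h_J|\le Cr^{|J|-2N}(g+|z|)$ for $|J|<2N$.

Apply (7) to $\chi z$ with $t=(\eta r)^2$, $0<\eta<1$. By (6), the value of the finite sum at a point of $B$ is the pairing of $z$ with an element of $C_\eta\mathcal T_0(B)$. Using (8) for the remainder, we obtain
$$\|z\|_{L^p(B)}\le C\|g\|_{L^p(\tau B)}+C\eta\|z\|_{L^p(\tau B)}+C_\eta|B|^{1/p}a_0(B).\tag{9}$$

(iii) Let $\phi_B=\chi/\int\chi$. Given $\phi\in\mathcal T_j(B)$ with $j<2N$, use the chain of $B$ to write
$$\phi=\Big(\phi-\phi_B\!\int\!\phi\Big)+\Big(\int\!\phi\Big)\Big(\sum_i(\phi_{B_{i+1}}-\phi_{B_i})+\phi_{B_0}\Big).$$
Each difference has zero mean. By Lemma 1 it has the form $\sum_l X_l^*\psi_l$ with $\psi_l\in Cr(B_i)\mathcal T_{j+1}(B_i)$ for the corresponding ball $B_i$. Since $r(B)\le\Lambda r(B_i)$, it follows that
$$a_j(B)\le C\sum_ia_{j+1}(B_i)+C\|w\|_{L^1(U)} .$$
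Lemma 5 gives $a_{2N}(B)\le Cg_{\tau B}$. Applying (5) $2N$ times, we get $\sum|B|a_0(B)^p\le C\|g\|_p^p$. Now sum the $p$th powers of (9) over $B$, and choose $\eta$ small enough to absorb the term containing $z$. ∎

## 4. Local Geometric Rigidity

### 4.1. An approximate Piola identity

In this subsection $M$ is equiregular and oriented, and $\Delta=\operatorname{div}_\mu\nabla_h$. We use local frames $Z_1,\dots,Z_n$ adapted to the filtration, with degrees $d_a$. We take $Z_1,\dots,Z_m$ orthonormal in $H$ and $\mu(Z_1,\dots,Z_n)=1$. Put
$$\Psi_{y,t}(\xi)=\exp\Big(\sum t^{d_a}\xi_aZ_a\Big)(y).$$

We need two known facts [KV, Vo]. First, as $t\to0$, the fields $\Psi_{y,t}^*(t^{d_a}Z_a)$ converge in $C^\infty_{\rm loc}(\mathbb R^n)$, uniformly in $y$, to the left-invariant frame of $\mathbb G_y$ in exponential coordinates. Second, if $f$ is Lipschitz on a measurable set $G$, then for almost every $x\in G$ the mappings $\Psi_{f(x),t}^{-1}\circ f\circ\Psi_{x,t}$ tend to $Df(x)$ uniformly on bounded subsets of $\Psi_{x,t}^{-1}(G)$.

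**Lemma 6.** *There is $\sigma_1$ with the following property. Let $B$ be a ball of small radius $r$ with $\sigma_1B\subset U$. Let $f$ be a Sobolev mapping, and put $\omega=E_{\sigma_1B}$.*

1. *There is $G\subset B$ with $|B\setminus G|\le C\omega|B|$ on which $f$ is $C$-Lipschitz and $E\le1$.*
2. *Let $\phi\in C_0^\infty(B)$ and $\psi\in C_0^\infty(M)$ satisfy $|\phi|+\sum r^{d_a}|Z_a\phi|\le1$ and $r|\nabla_h\psi|+r^2|\Delta\psi|\le1$. Then*
$$\Big|\int_B\Big(\langle\nabla_h\phi,\nabla_h(\psi\circ f)\rangle+\phi\,(\Delta\psi)\circ f\Big)d\mu\Big|\le C\omega r^{-2}|B|.\tag{10}$$

*Proof.* Take $G=\{x\in B:\mathcal M(E\mathbf 1_{\sigma_1B})\le1\}$, less a null set. Since $|D_hf|\le1+E$, assertion 1 follows from the weak type inequality and the pointwise form of the Poincaré inequality, applied to the functions $d(f,z)$.

If $\omega\ge c$, then (10) is trivial. So assume that $G$ is nonempty. Losing arbitrarily little measure, assume also that $G$ is compact. Composing with an isometry, we keep $f(G)$ in a fixed compact set. Put $\tilde f=f\circ\pi$, where $\pi$ is a Borel nearest-point mapping onto $G$.

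(i) *Averaging measures.* Fix a smooth even probability density on $\mathbb R^n$ with small support. Let $\nu_{x,t}$ be its image under $\Psi_{x,t}$; it is supported in $B(x,t)$. Put
$$b_t(x)=\nu_{x,t}\{\operatorname{dist}(\cdot,G)<3t\}.$$
This function equals 1 where $\operatorname{dist}(x,G)\le2t$ and vanishes where $\operatorname{dist}(x,G)\ge4t$. For $\rho<r$ and $x\in B$ define the probability measure
$$\nu_x=b_\rho(x)\nu_{x,\rho}+\sum_{t=2\rho,4\rho,\dots}\big(b_t(x)-b_{t/2}(x)\big)\nu_{x,t}.$$
Only the scales $t\in(\ell/4,\ell]$ occur, where $\ell=\ell(x)=\max(\rho,\operatorname{dist}(x,G))\le2r$. Thus $\nu_x$ depends smoothly on $x$, with uniform bounds in the charts $\Psi_{x,\ell}$. On the support of $\nu_x$ we have $d(\tilde f(z),\tilde f(x))\le C\ell$.

(ii) *Smoothing.* Put $\Theta(y,\cdot)=\Psi_{y,1}^{-1}$. Define $f_\rho(x)$ as the solution $y$ of
$$\int\Theta(y,\tilde f(z))\,d\nu_x(z)=0.\tag{11}$$
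For small $r$, the left side is $C^1$-close to an invertible affine function of $y$ on a fixed small coordinate ball. So there is at most one solution in that ball.

Write (11) in the charts $\Psi_{x,\ell}$ and $\Psi_{\tilde f(x),\ell}$, dividing its $a$th component by $\ell^{d_a}$. As a function of the unknown $\zeta$, the left side becomes a $C^1$-small perturbation of $\int\log(\zeta^{-1}\zeta')\,d\lambda(\zeta')$. Here the product is taken in $\mathbb G_{\tilde f(x)}$, and $\lambda$ is a probability measure with uniformly bounded support. The $j$th layer of this integral is $-\zeta_j$ plus a polynomial in the lower layers. Hence it has exactly one zero, which is uniformly bounded and nondegenerate.

By the implicit function theorem, $f_\rho$ exists, is smooth, and has bounded derivative in these charts. In other words, if $(D_{ba})$ is the matrix of $df_\rho(x)$ in the frames $Z$, then
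$$\hat D_{ba}=\ell^{d_a-d_b}D_{ba}\quad\text{is bounded.}$$

Let $x$ be a density point of $G$ at which $f|_G$ is differentiable. Near $x$ we have $\nu_{x'}=\nu_{x',\rho}$. As $\rho\to0$, the rescalings of $\tilde f$ converge locally uniformly to $A=Df(x)$. The limit of (11) at the point $\xi$ is solved by $\zeta=A\xi$, because $A$ is a homomorphism and the density is even. Therefore $f_\rho(x)\to f(x)$ and $\hat D(x)\to Df(x)$.

(iii) *Stokes' formula.* Put $W=\nabla_h\psi$. Integrating $d(\phi\,f_\rho^*(i_W\mu))$ gives
$$\int_B\Big(\sum_{a\le n}\sum_{b\le m}\ell^{d_a-1}Z_a\phi\,(\operatorname{adj}\hat D)_{ab}\,W_b\circ f_\rho+\phi\det\hat D\,(\Delta\psi)\circ f_\rho\Big)d\mu=0 .$$
The integrand is bounded by $Cr^{-2}$, so $B\setminus G$ contributes at most $C\omega r^{-2}|B|$.

On $G$ we have $\ell=\rho\to0$, and the terms with $d_a>1$ disappear. By (3), $\det\hat D$ tends to $1+O(E)$. The horizontal block of $\operatorname{adj}\hat D$ tends to $(D_hf)^t+O(E)$, since for $E<1/2$ its limit is $J_f(D_hf)^{-1}$. So the limit of the integrand on $G$ differs from the integrand of (10) by $O(r^{-2}E)$. Finally, the integrand of (10) is $O(r^{-2}(1+E))$ on $B\setminus G$. ∎

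### 4.2. Qualitative local rigidity

We return to the general setting. Fix $\sigma$ larger than $2\sigma_1$ and twice the constant of Lemma 12 in the Appendix.

**Lemma 7.** *Let $B_k$ be balls with $\sigma B_k\subset U$. Assume that they all equal one small ball, or that their radii tend to zero. Let $f_k$ be $\delta_k$-small on $\sigma B_k$, with $\delta_k\to0$. Then the $f_k$ are uniformly Lipschitz on sets $G_k\subset2B_k$ with $|2B_k\setminus G_k|=o(|B_k|)$.*

*Suppose that the $f_k(G_k)$ stay in a compact set. Then, in scaling charts and along a subsequence, $f_k$ converges in measure on the limit of the balls $\frac32B_k$ to a local isometry $f$ of the limit systems. The matrices $F_k$ of $D_hf_k$ in the orthonormal frames converge in measure to the matrix $F$ of $D_hf$.*

*Proof.* In case (a), Lemma 12 allows us to take $G_k=2B_k$. By the Arzelà–Ascoli theorem and Lemma 3, a subsequence converges uniformly to a smooth local isometry.

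In case (b), take $G_k$ from Lemma 6. By (4), a subsequence converges in measure to a Lipschitz mapping $f$. For $\psi\in C^\infty_0(D)$, the horizontal gradients of $\psi\circ f_k$ are bounded on $G_k$ and tend to zero in $L^1$ off $G_k$. So they converge weakly in $L^1$. Passing to the limit in (10), we obtain
$$\Delta(\psi\circ f)=(\Delta'\psi)\circ f$$
weakly, where $\Delta$ and $\Delta'$ are the sub-Laplacians of the limit systems and measures.

We now bootstrap as in [CL]. If all functions $\psi\circ f$ have $l\geq1$ horizontal derivatives in $L^2_{\rm loc}$, then by [RS] they have $l+1$. Hence $f$ is smooth. Applying the equation to $\psi$ and $\psi^2$ gives $|\nabla_h(\psi\circ f)|=|\nabla_h\psi|\circ f$. Thus $F$ is orthogonal, and $f$ is a local isometry.

In both cases, $F_k\mathbf 1_{G_k}$ is bounded. It converges weakly to $F$, as we see by passing to the limit in the chain rule for $\psi\circ f_k$. Its squared Hilbert–Schmidt norm is at most $m+Ce_{f_k}$, while that of $F$ equals $m$. Therefore the convergence is strong in $L^2$. ∎

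The next lemma is known for Carnot groups [LO]. We need it for the tangent cones at singular points as well.

**Lemma 8.** *A local isometry between nilpotent systems has a locally constant matrix $F$.*

*Proof.* Let $\mathbb F$ be the free Carnot group of step $s$ with $m$ generators. A nilpotent system defines a locally transitive action of its Lie algebra. Hence it is locally isomorphic to a *model* $K\backslash\mathbb F$, equipped with the projections of the left-invariant generators. Here $K$ is a connected subgroup of codimension $n$. The existence of the $\zeta_j$ forces $K\subset[\mathbb F,\mathbb F]$.

Models are complete, real-analytic, and diffeomorphic to $\mathbb R^n$. By Lemma 11 in the Appendix, it suffices to consider a global isometry between two models.

The Lie algebras $\mathfrak k$ of the groups $K$ form a compact subset of a Grassmannian. If $\mathfrak k_j\to\mathfrak k$, the corresponding systems converge in $C^\infty$ in the charts $\xi\mapsto K_j\exp\xi$, with $\xi$ near $0$ in a complement of $\mathfrak k$. By the Arzelà–Ascoli theorem and Lemma 3, there is therefore a constant $C$ such that $|Y_iF|\le C$ at the base point for all base-point-preserving isometries between models.

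Changing the base point conjugates $K$, and replacing $Y_i$ by $RY_i$ dilates $K$. Both operations produce models. Hence $R|Y_iF|\le C$ at every point and for every $R>0$. ∎

**Lemma 9.** *For every $\eta>0$ there is $\delta>0$ with the following property. If $r(B)\le\delta$, $\sigma B\subset U$, and $f$ is $\delta$-small on $\sigma B$, then $\operatorname{osc}(v,B)\le\eta$.*

*Proof.* Take counterexamples $f_k,B_k$ with $\delta_k\to0$. The contribution of $B_k\setminus G_k$ to the oscillation tends to zero, because $|v_k|\le C(1+E_k)$. If $f_k(G_k)$ misses the support of $d\iota$, then $v_k=-(X_i\iota)_i$ on $G_k$, and we are done.

Otherwise Lemmas 7 and 8 show that $F_k$ converges in measure to a constant matrix. In orthonormal frames $X$ and $X'$ of the source and target,
$$X_i(\iota\circ f_k)=\sum_j(F_k)_{ji}(X'_j\iota)\circ f_k .$$
The smooth factors vary by $O(r(B_k))$ on $G_k$, as do the coefficients of a change of frame. Hence $\operatorname{osc}(v_k,B_k)\to0$, a contradiction. ∎

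## 5. Global Geometric Rigidity

All norms in this section are taken over $U$.

**Lemma 10.** *There are $\delta_1>0$ and $C$ with the following property. Suppose that $\|v\|_1\le\delta_1$ and, in case (a), that $f$ is locally $(1+\delta_1)$-bi-Lipschitz. Then*
$$\|v\|_p\le C(\|E\|_p+\|u\|_p).$$

*Proof.* Lemma 4 and Proposition 1 give
$$\|v\|_p\le C\big(\|E\|_p+\|u\|_p+\|\tilde v\|_{2p}^2\big).\tag{12}$$
Take $\eta>0$, the corresponding $\delta$ of Lemma 9, and $\delta_1\le\delta$. Consider a ball $B\ni x$ occurring in the definition of $\tilde v^\#(x)$. There are three possibilities.

* If $r(B)>\delta$, then $\operatorname{osc}(\tilde v,B)\le C_\eta\|v\|_1$.
* If $r(B)\le\delta$ and $f$ is $\delta$-small on $\sigma B$, then $\operatorname{osc}(\tilde v,B)\le2\min(\eta,\mathcal Mv(x))$.
* Otherwise we are in case (b), and $\operatorname{osc}(\tilde v,B)\le1\le\delta^{-1}\mathcal ME(x)$.

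Consequently
$$(\tilde v^\#)^2\le4\eta\,\mathcal Mv+C_\eta\mathcal ME+C_\eta\|v\|_1^2 .$$
Lemma 2 with exponent $2p$ and the maximal theorem now give
$$\|\tilde v\|_{2p}^2\le C\eta\|v\|_p+C_\eta\|E\|_p+C_\eta\delta_1\|v\|_p .$$
The first constant is independent of $\eta$, because $\sigma$ is. Choose $\eta$, then $\delta_1$, and absorb the terms containing $\|v\|_p$ in (12). ∎

*Proof of (1) and of Theorem 2.* Suppose that the estimate fails. Then there are mappings $f_k$, locally $(1+1/k)$-bi-Lipschitz in case (a), with
$$t_k:=\mathcal D_p(f_k)>k\|E_k\|_p .$$
Since $t_k\le C(1+\|E_k\|_p)$, we have $\|E_k\|_p\to0$. We pass to subsequences without comment.

(i) *The numbers $t_k$ tend to zero.* Compose $f_k$ with isometries so that Lemma 7 applies on one small ball. Its compactness hypothesis then passes to overlapping balls. Hence $f_k$ converges in measure on $U$, together with its horizontal differential, to a local isometry $f$.

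This $f$ is the restriction of an isometry. Under (A2) this follows by unique continuation. Under (A1), $f$ is open and hence onto, and a surjective 1-Lipschitz self-mapping of a compact metric space is an isometry.

Composing with $f^{-1}$, we get $u_k\to0$ and $v_k\to0$ in measure. Since $|v_k|\le C(1+E_k)$, the convergence holds in $L^p$. So $t_k\to0$. We now renormalize $f_k$ by isometries so that $\|u_k\|_{W^{1,p}}\le2t_k$.

(ii) *Linearization.* We may assume that $u_k/t_k\to u_\infty$ weakly in $W^{1,p}$ and strongly in $L^p$. Put $V=\Pi u_\infty$. For smooth $\psi$ that is constant outside a compact set,
$$\psi\circ f_k-\psi=d\psi(\Pi u_k)+O(|u_k|^2).$$
Both $|u_k|^2$ and $\tilde v_k^2$ have $L^1$-norm $O(t_k^{\min(p,2)})=o(t_k)$. Thus $(\psi\circ f_k-\psi)/t_k\to V\psi$ in $L^1$. In particular, $u_\infty=V\iota$.

Write $\Gamma(\psi,\chi)=\langle\nabla_h\psi,\nabla_h\chi\rangle$. For the components of $\iota$ we have
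$$\Gamma(\iota_a\circ f_k,\iota_b\circ f_k)=\Gamma(\iota_a,\iota_b)\circ f_k+O(E_k+E_k^2).$$
Substitute $\iota\circ f_k=\iota+u_k$. This gives
$$\Gamma(\iota_a,u_{k,b})+\Gamma(u_{k,a},\iota_b)-\big[\Gamma(\iota_a,\iota_b)\circ f_k-\Gamma(\iota_a,\iota_b)\big]=O(E_k+\tilde v_k^2);$$
where $E_k>1$, we have used that the left side is $O(1+|v_k|)$. Dividing by $t_k$ and passing to the limit, we obtain
$$\Gamma(\iota_a,V\iota_b)+\Gamma(V\iota_a,\iota_b)=V\Gamma(\iota_a,\iota_b).$$
The covectors $d\iota_a$ span $T^*U$, so the Lie derivative of the cometric along $V$ vanishes as a distribution. Equivalently, the function $P_V(\lambda)=\langle\lambda,V\rangle$ on $T^*U$ satisfies $\{\mathcal H,P_V\}=0$.

(iii) *The field $V$ is smooth.* By (ii), $P_V\circ\mathcal G_1=P_V$ almost everywhere on the set of covectors whose geodesics stay in $U$. Fix $x_0\in U$ and a nearby regular partner. In local coordinates there is a ball $O$ of covectors on which $\exp_x$ is a diffeomorphism for all $x$ near $x_0$, with geodesics staying in $U$. Choose $\varkappa_b\in C_0^\infty(O)$ with $\int\lambda_a\varkappa_b\,d\lambda=\delta_{ab}$. Then, for almost all $x$ near $x_0$,
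$$V_b(x)=\int\varkappa_b(\lambda)\,P_V(\mathcal G_1(x,\lambda))\,d\lambda .$$
The substitution $y=\exp_x\lambda$ turns the right side into an integral of $V(y)$ against a smooth kernel. Thus $V$ is smooth, and its local flow consists of local isometries.

(iv) *The flow extends.* There is a smooth family of isometries $\varphi_t$ of $M$, for small $|t|$, with $\varphi_0=\mathrm{id}$ and velocity $V$ on $U$ at $t=0$. Under (A1) this is the flow of $V$.

Under (A2), extend the flow from a small ball $B\subset U$ to isometries $\varphi_t$. By unique continuation, they agree with the flow on each relatively compact subdomain of $U$ for small $|t|$. By the Arzelà–Ascoli theorem and unique continuation, they depend continuously on $t$. Smoothness in $(t,x)$ follows from the equations $d(\varphi_t(q_i),\varphi_t(x))=d(q_i,x)$, with $q_i\in B$ chosen by $(*)$.

(v) *Contradiction.* Put $f_k'=\varphi_{-t_k}\circ f_k$, and denote the velocity of $\varphi_t$ at $t=0$ again by $V$. Then
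$$u_k'=u_k-t_k(V\iota)\circ f_k+O(t_k^2),$$
so $\|u_k'\|_p=o(t_k)$. Also $\|v_k'\|_1\to0$, and $E_k$ is unchanged. Lemma 10 gives $\|u_k'\|_{W^{1,p}}=o(t_k)$. This contradicts the definition of $t_k$. ∎

*Proof of (2).* We may increase $p$ so that $W^{1,p}(U)\subset L^\infty(U)$. For small $\varepsilon$, estimate (1) gives an isometry $\theta$ such that $g=\theta^{-1}\circ f$ satisfies the first inequality and $|\iota\circ g-\iota|\le C\varepsilon$. It remains to use $d(x,y)\le C|\iota(x)-\iota(y)|^{1/s}$ for $x\in\overline U$ and $y$ near $x$.

For $\varepsilon$ bounded below, choose $\theta$ with $d(f(x_*),\theta(x_*))\le C$. Then both quantities in (2) are at most $C(1+\varepsilon)$. ∎

By Theorem 2, the same argument proves (2) on oriented equiregular manifolds for the quasi-isometries of [IV], which are not assumed to be locally injective.

*Proof of the Corollary.* These groups are equiregular and oriented, and they satisfy (A2). For $g=\theta^{-1}\circ f$ and its associated $u,v$, the chain rule gives $|D_hg-I|\le C(|v|+|u|+e_f)$. The isometries fixing the identity form a $C^\infty_{\rm loc}$-compact set by Lemma 3, and left translations do not change $D_h\theta$. Hence $|D_h\theta(g(x))-D_h\theta(x)|\le C|u(x)|$, uniformly in $\theta$. Now use $D_hf=(D_h\theta\circ g)D_hg$ and Theorem 2. ∎

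*Proof of Theorem 3.* Suppose that mappings $f_k$ have errors $\varepsilon_k$ and
$$t_k:=\inf_\theta\sup d_R(\theta\circ f_k,\mathrm{id})>k\varepsilon_k .$$
Then $\varepsilon_k\to0$, so a subsequence converges uniformly to an isometry. Hence $t_k\to0$, and we may assume that $\sup d_R(f_k,\mathrm{id})\le2t_k$.

Near a given point choose $q_i$ by $(*)$. In local coordinates we may assume that $(f_k(q_i)-q_i)/t_k$ converges. The equations
$$d(f_k(q_i),f_k(x))=d(q_i,x)+o(t_k)$$
then show that $(f_k(x)-x)/t_k$ converges uniformly to a smooth field. Finitely many such neighborhoods cover $M$, so we obtain a smooth field $V$ on $M$.

Let $(x,y)$ be a regular pair with initial covector $\lambda$. Linearizing the distance at this pair gives $P_V(\lambda)=P_V(\mathcal G_1\lambda)$. Moving $x$ slightly along the geodesic gives $P_V(\mathcal G_t\lambda)=P_V(\mathcal G_1\lambda)$ for small $t\geq0$. So the quadratic form $\{\mathcal H,P_V\}$ vanishes on an open subset of each $T_x^*M$, and hence everywhere.

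Thus the flow $\varphi_t$ of $V$ consists of isometries, and $\sup d_R(\varphi_{-t_k}\circ f_k,\mathrm{id})=o(t_k)$. This is a contradiction. ∎

## 6. Appendix

### 6.1. Extension of local isometries

The following is the sub-Riemannian form of a classical Riemannian theorem. Its proof uses only Section 2.4.

**Lemma 11.** *Let $M$ and $M'$ be complete, simply connected, real-analytic sub-Riemannian manifolds of the same dimension. Every germ of a local isometry from $M$ to $M'$ extends to an isometry.*

*Proof.* The cotangent lift $f_*$ of a local isometry intertwines the geodesic flows. If $z$ is a nearby regular partner of $x$, then $f=\exp'_{f(z)}\circ f_*\circ\exp_z^{-1}$ near $x$. So $f$ is analytic.

We first continue $f$ along a normal geodesic $\lambda(t)$, $0\le t\le1$, starting in its domain. The mapping $T_t=\mathcal G'_t\circ f_*\circ\mathcal G_{-t}$ is defined and analytic near the curve $(t,\lambda(t))$, and it equals $f_*$ for small $t$. By analyticity it is locally independent of $t$, maps fibers to fibers, and preserves the tautological form and the Hamiltonian. Hence $T_t$ is the cotangent lift of a local isometry $f_t$, and the $f_t$ continue $f$ along the geodesic.

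Now fix $x$. Choose $z$ and a ball in $T_z^*M$ that $\exp_z$ maps diffeomorphically onto a neighborhood $O$ of $x$. Let $f$ be any germ of a local isometry at a point of $O$. Continue it back along the corresponding geodesic to a germ $g$ at $z$. Then
$$f=\exp'_{g(z)}\circ g_*\circ\exp_z^{-1}.$$
The right side is analytic on all of $O$. By analyticity it takes the cometric to the cometric, so it is a local isometry on $O$.

Thus every germ at a point of $O$ extends to $O$, and germs can be continued along all paths. The monodromy theorem extends $f$ and $f^{-1}$ globally. The extensions are mutually inverse and preserve lengths. ∎

The roto-translation group is $\mathbb R^2\times S^1$ with the orthonormal frame $X_1=\cos\vartheta\,\partial_x+\sin\vartheta\,\partial_y$, $X_2=\partial_\vartheta$. Its normalized Reeb field $T=[X_1,X_2]$ satisfies $[T,X_1]=0$ and $[T,X_2]=-X_1$.

A local isometry preserves $T$ up to sign. Hence it preserves the pair of null directions of the Lie derivative of the metric along $T$, which are those of $X_1$ and $X_2$. The commutation relations prevent their interchange. So it takes $X_i$ to $\pm X_i$. All sign changes are generated by the isometries $(x,y,\vartheta)\mapsto(-x,-y,\vartheta)$ and $(x,y,\vartheta)\mapsto(x,-y,-\vartheta)$. A local mapping preserving the frame is a left translation. This proves (A2) for this group.

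### 6.2. Quasi-isometries on the balls

**Lemma 12.** *There is $\sigma_2$ such that, for small $r$ and $1\le K\le2$, a locally $K$-bi-Lipschitz mapping $f\colon B(x,\sigma_2r)\to M$ is $K$-bi-Lipschitz on $B(x,r)$.*

*Proof.* The mapping is a local homeomorphism that changes lengths by a factor of at most $K$. So a curve starting at $f(z)$ lifts from $z$ if $K$ times its length is less than the distance from $z$ to the boundary. It therefore suffices to prove injectivity on $B(x,10r)$ and then lift shortest curves.

Put $R=\sigma_2r/2$. Consider the pairs $a\ne b$ in $\overline B(x,R)$ with $f(a)=f(b)$ and $d(x,a)<R$. If there are any, the quotient $d(a,b)/(R-d(x,a))$ attains a minimum $\gamma$ on them, by local injectivity and compactness. It suffices to bound $\gamma$ below by a constant depending only on $M$.

Let $a,b$ be a minimizing pair, put $\rho=d(a,b)$, and suppose that $\gamma$ is small. By minimality, $f$ is injective on $B(z,\rho/4)$ for every $z\in B(a,\rho/(4\gamma))$. Hence $f$ has a continuous inverse from $B(f(z),\rho/8)$ into $B(z,\rho/4)$.

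The image of a shortest curve from $a$ to $b$ is a $2\rho$-Lipschitz loop on $[0,1]$. Move $f(a)$ into a fixed compact set by an isometry, and contract this loop radially in the chart $\Phi_{f(a),\rho}$. By (4), the square of the homotopy splits into at most $C$ cells whose images have diameter less than $\rho/8$. Lift the homotopy cell by cell. The lift stays in $B(a,C\rho)$, so the lifting is possible when $\gamma$ is small. This forces $a=b$, a contradiction. ∎

### 6.3. Examples

*The orders in (2) are sharp.* Let $U$ be a ball about the identity in a Carnot group of step $s$, and let $f$ be the dilation by $1+\varepsilon$. Its horizontal differential is at distance at least $\varepsilon$ from every orthogonal matrix, so the first order cannot be improved.

Every isometry has the form $\theta(x)=a\cdot Ax$, where $A$ is a graded automorphism preserving the norm of each layer [LO]. Take $z=\exp Z\in U$ with $Z\neq0$ in the last layer, so that $z$ is central. Comparing $f$ and $\theta$ at the identity and at $z$ gives
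$$2\sup_Ud(f,\theta)\ge d(f(z),Az)\ge c\,|(1+\varepsilon)^sZ-AZ|^{1/s}\ge c'\varepsilon^{1/s}.$$

*The hypothesis "(A1) or (A2)" cannot be dropped.* Take a closed smooth Riemannian surface containing a flat round disk $U$, such that no open set outside $\overline U$ is flat. In a coordinate chart around $\overline U$, the metric agrees with the Euclidean one to infinite order on $\partial U$. So the translation of $U$ by a vector of length $t$ has strain $O(t^j)$ for every $j$. Every isometry of the surface preserves $U$, and hence stays at distance at least $ct$ from this translation.
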